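\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=30truemm]{geometry}
\usepackage{hyperref}

\title[Full termination of the K\"ahler MMP]{Full termination of the K\"ahler MMP for generalized pairs with big boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{termination of flips, compact K\"ahler space, generalized pair, $L^2$ estimates}
\subjclass[2020]{14E30, 32J27}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setup}[thm]{Setup}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ord}{\operatorname{ord}}
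\newcommand{\reg}{\mathrm{reg}}

\begin{document}

\begin{abstract}
A generalized klt pair on a compact K\"ahler space admits only finitely many sequences of steps of the minimal model program, provided that its generalized boundary or its adjoint class is big. The nef part may be transcendental, and the extremal rays may be chosen freely. This removes the projectivity assumption from a theorem of Hashizume. We also prove that every MMP terminates for a log canonical pair twisted by a K\"ahler class. The main tool is a bound for the degrees of local cyclic covers, which we derive from $L^2$ estimates.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All spaces are complex analytic, and they are reduced and irreducible unless otherwise stated.

Hashizume \cite[Theorem 1.1]{has} bounded the length of every minimal model program (MMP) of a projective klt pair $(X,\Delta)$ for which $\Delta$ or $K_X+\Delta$ is big. We extend his theorem to compact K\"ahler spaces. A space that is not Moishezon has no big divisor, so the positivity has to be carried by a $(1,1)$-class. The natural setting is therefore that of generalized pairs with transcendental nef part \cite{dhy}.

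\begin{thm}[Full termination]\label{thm--main}
Let $(X,B+\beta)$ be a generalized klt pair on a compact K\"ahler space. Assume that $B+\beta_X$ or $K_X+B+\beta_X$ is big. Then there is an integer $N$ such that no $(K_X+B+\beta_X)$-MMP has more than $N$ steps.
\end{thm}

\begin{thm}[Finiteness of marked models]\label{thm--models}
Under the same assumptions, these MMP reach only finitely many marked models. In particular, they reach only finitely many marked minimal models and marked total spaces of Mori fiber spaces.
\end{thm}

\begin{thm}[Log canonical pairs]\label{thm--lc}
Let $(X,B)$ be an lc pair on a compact K\"ahler space, and let $\omega$ be a K\"ahler class on $X$. Then every $(K_X+B+\omega)$-MMP terminates.
\end{thm}

The dimension is arbitrary, the coefficients are real, and no $\Q$-factoriality is assumed. Hashizume's theorem is the case of Theorem \ref{thm--main} in which $X$ is projective and $\beta=0$.

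\subsection{Comparison with previous results}

For projective klt pairs with big boundary, termination with scaling is due to Birkar--Cascini--Hacon--M\textsuperscript{c}Kernan \cite{bchm}. Han--Qi--Zhuang \cite{hqz} bounded the Cartier indices along an arbitrary MMP of such a pair. Their bound led to termination results in dimension at most five \cite{hlz}, and then to Hashizume's theorem. Hu--Huang \cite{hh} extended that theorem to lc pairs that are projective over a base and whose boundary contains a relatively ample divisor. All these results are algebraic.

On compact K\"ahler spaces of arbitrary dimension, Hacon--Xie \cite{hx} constructed the MMP for generalized klt pairs and proved its termination with scaling when $B+\beta_X$ is big. Termination with scaling for ordinary pairs, without bigness, is treated by Hacon--Wang \cite{hw} and Hu--Liu \cite{hl}. Arbitrary sequences of flips are treated in \cite{oai} for K\"ahler fourfolds with rational data.

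Theorem \ref{thm--main} removes the scaling rule from the termination theorem of Hacon--Xie and adds a uniform bound. It settles the big klt case of the termination conjecture for generalized K\"ahler pairs stated in the introduction of \cite{hw}. Theorem \ref{thm--lc} is the K\"ahler counterpart of the termination statement of \cite[Theorem 1.1]{hh} over a point.

We do not prove termination without a positivity assumption. In the lc case we treat neither an additional arbitrary nef part nor the uniform bound.

\subsection{Strategy of the proof}

Fix a model $X_0$ in the MMP. To a later model $Y$ and a divisor $w$ over $X_0$ we attach a linear form $\ell_{Y,w}$ on cohomology classes. It records the coefficient of $w$ in the difference between the pullbacks of a class from $Y$ and from $X_0$. These forms take over the role of the extremal-ray functions of \cite{has}. As in that paper, finiteness comes from a bound on denominators together with a bound on size.

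The projective bound on denominators \cite{hqz} rests on counting sections of a big divisor and on the theory of local volumes of algebraic singularities \cite{xz}. In our situation there may be no sections, and the singularities need not be algebraic. We argue analytically. On a local cyclic cover, the Ohsawa--Takegoshi theorem gives, for every character, an eigenfunction whose integrability exponent is bounded from below. If there are many characters, some linear combination of these functions vanishes to high order at a point close to the fixed point. Skoda's division theorem shows that this is impossible. This last step serves as a substitute for an Izumi-type inequality of Zhuang \cite{zhuang}.

It follows that divisors of bounded log discrepancy give only finitely many forms $\ell_{Y,w}$. By the negativity lemma, the K\"ahler cones of any two models in a sequence of flips are separated by the difference of two such forms. Hence the sequence is finite. This argument needs neither the existence of minimal models nor an induction through the bases of Mori fiber spaces. For lc pairs we run it on an lc center, in the spirit of special termination and of \cite{hh}.

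The only input from recent preprints is an upper bound for minimal log discrepancies in terms of the dimension (Theorem \ref{thm--mld}).

\subsection{Corollaries and applications}

\begin{cor}\label{cor--cy}
Let $(X,B)$ be a klt pair on a compact K\"ahler space with $c_1(K_X+B)=0$, and let $\alpha$ be a big $(1,1)$-class on $X$. Then the lengths of all $\alpha$-MMP are bounded.
\end{cor}

\begin{cor}\label{cor--trans}
Let $X$ be a normal compact K\"ahler space carrying a big $(1,1)$-class of degree zero on every curve. Then the conclusions of Theorems \ref{thm--main} and \ref{thm--models} hold for every generalized klt pair on $X$.
\end{cor}

\begin{cor}\label{cor--scaling}
Let $(X,B)$ be an lc pair on a compact K\"ahler space. A $(K_X+B)$-MMP with scaling of a K\"ahler class is finite whenever its scaling numbers are bounded away from zero.
\end{cor}

\subsection{Organization of the paper}

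Section \ref{sec--pre} fixes the terminology and lists the results that we quote. Section \ref{sec--cover} contains the bound for local cyclic covers. The forms $\ell_{Y,w}$ are studied in Section \ref{sec--forms} and are used in Section \ref{sec--sep} to separate K\"ahler cones. Section \ref{sec--main} completes the proofs.

\section{Preliminaries}\label{sec--pre}

\subsection{Definitions}

We follow \cite{km} and \cite{fujino-mmp} for singularities of pairs. The $\R$-Cartier condition is understood locally. Resolutions of compact K\"ahler spaces are taken to be K\"ahler. We normalize $dd^c$ by $dd^c\log|z|^2=[z=0]$. For a possibly singular volume form $\mu=e^{-u}d\lambda$, where $d\lambda$ is the Lebesgue measure of a chart, we put $\Ric\mu=dd^cu$.

\begin{defn}[Classes]
Let $Y$ be a normal compact space. We write $N(Y)\subset H^2(Y,\R)$ for the space of \emph{$(1,1)$-classes}, that is, classes of smooth $(1,1)$-forms with local potentials. It is the kernel of $H^2(Y,\R)\to H^2(Y,\cO_Y)$; see \cite[\S 4.6]{bg}.

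Let $M(Y)\subset H^2(Y,\R)$ be the space of classes that vanish on every integral $1$-cycle orthogonal to $N(Y)$. Then $M(Y)$ is defined over $\Q$ and contains $N(Y)$.
\end{defn}

\begin{defn}[Generalized pairs]
A \emph{generalized pair} $(X,B+\beta)$ on a normal compact K\"ahler space is given by a projective resolution $\nu\colon X'\to X$, a nef class $\beta\in N(X')$, and an $\R$-divisor $B'$ with simple normal crossing support, such that $B=\nu_*B'\ge0$ and
$$K_{X'}+B'+\beta=\nu^*\kappa\qquad\text{for some }\kappa\in N(X).$$
We write $\kappa=K_X+B+\beta_X$. We may replace $X'$ by a higher model and $\beta$ by its pullback. Log discrepancies are those of $(X',B')$. The pair is \emph{generalized klt} if they are all positive.

For $\alpha\in N(X)$, we say that $B+\beta_X+\alpha$ is \emph{big} if $B'+\beta+\nu^*\alpha$ becomes a big class after adding some $\nu$-exceptional $\R$-divisor. This property is also called modified bigness. A class $\alpha\in N(X)$ is big if $\nu^*\alpha$ is big.
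\end{defn}

\begin{defn}[Minimal model program]\label{defn--step}
Let $X$ be a normal compact K\"ahler space and $\kappa\in N(X)$. A \emph{step of a $\kappa$-MMP} is a diagram
$$X\overset{f}{\longrightarrow}Z\overset{f^+}{\longleftarrow}X^+$$
of locally projective bimeromorphic morphisms of normal compact spaces, with $X^+$ K\"ahler, which satisfies the following.
\begin{enumerate}
\item The morphism $f$ is not an isomorphism, and $R^if_*\cO_X=0$ for $i>0$. The curves contracted by $f$ are exactly those whose class lies in a certain $\kappa$-negative ray $R\subset M(X)^*$.
\item The morphism $f^+$ is small. There is a class $\kappa^+\in N(X^+)$, positive on the curves contracted by $f^+$, such that
$$p^*\kappa=q^*\kappa^++\Phi$$
on a common resolution $p\colon W\to X$, $q\colon W\to X^+$, where $\Phi$ is a $q$-exceptional $\R$-divisor.
\end{enumerate}
A \emph{$\kappa$-MMP} is a sequence of such steps. The spaces that it reaches, with their bimeromorphic maps from $X$, are its \emph{marked models}. We identify marked models that are isomorphic compatibly with these maps.

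In Theorem \ref{thm--lc} and Corollary \ref{cor--scaling} the models are understood to be pairs, as usual: $K_Y+B_Y$ is $\R$-Cartier on each model $Y$, where $B_Y$ is the transform of $B$.
\end{defn}

\begin{rem}
The usual flips and divisorial contractions are steps in this sense. For them, the vanishing in (1) is a standard consequence of the relative vanishing theorems.

The space $M(X)$ matters only for non-rational singularities. If $X$ has rational singularities, for instance in the generalized klt case, then $H^2(X)$ is a pure Hodge structure with $(1,1)$-part $N(X)$, and $M(X)=H^2(X,\R)$. Proportionality of curves can then be tested on $N(X)$, and on Cartier divisors if $X$ is projective. For arbitrary singularities, it can be tested on $N(X)$ when $f$ is projective, because the ratios between contracted curves are then rational.
\end{rem}

\subsection{Known and basic results}

We use Hironaka's resolution theorem and Chow lemma \cite{hironaka}, and the negativity lemma \cite[Lemma 3.39]{km}, without further comment.

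\begin{lem}\label{lem--step}
Consider a step as in Definition \ref{defn--step}. Let $C\subset Z$ be the set over which $f$ or $f^+$ is not an isomorphism. Let $\zeta\in R$ be normalized by $\zeta(\kappa)=-1$.
\begin{enumerate}
\item The divisor $\Phi$ is effective, and its support is the preimage of $C$.
\item The step is determined by $\zeta$.
\item There is a linear map $M(X)\to M(X^+)$, $D\mapsto D^+$, which sends $N(X)$ to $N(X^+)$ and $\kappa$ to $\kappa^+$, such that
$$q^*D^+=p^*D+\zeta(D)\Phi.$$
The classes $D$ and $D^+$ have the same restriction over $Z\setminus C$.
\item The step is a step of a $D$-MMP for every $D\in N(X)$ with $\zeta(D)<0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The divisor $\Phi$ is exceptional over $Z$. It is non-positive on every curve contracted to a point of $Z$, and it is negative on such a curve unless both $p$ and $q$ contract it. The claim follows from the negativity lemma.

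(2) The fibers of $f$ are connected by curves, so $R$ determines $f$. Suppose that $X_1^+$ and $X_2^+$ are two choices of $X^+$. On a common resolution, $\Phi_1-\Phi_2$ is exceptional over both, nef over $X_1^+$, and anti-nef over $X_2^+$. Hence it is zero. Therefore the morphisms to $X_1^+$ and $X_2^+$ contract the same curves, and $X_1^+\cong X_2^+$.

(3) The exponential sequence gives $R^1f_*\Z=0$ and $R^2f_*\Z\cong R^1f_*\cO_X^*$. A numerically trivial line bundle on a projective fiber has torsion first Chern class. By the Leray spectral sequence, a class in $H^2(X,\R)$ that vanishes on all contracted curves therefore comes from a unique class on $Z$ (cf.~\cite[\S12.1]{km92}). Write $D+\zeta(D)\kappa=f^*D_Z$ and put
$$D^+=(f^+)^*D_Z-\zeta(D)\kappa^+.$$
The formula for $q^*D^+$ follows. Since $H^2(Z,\cO_Z)\cong H^2(X,\cO_X)$, we have $D^+\in N(X^+)$ when $D\in N(X)$.

Let $\gamma^+$ be an integral $1$-cycle orthogonal to $N(X^+)$. The $q$-exceptional prime divisors are numerically independent over $X^+$. So $\gamma^+$ lifts to a rational $1$-cycle $\gamma$ on $W$ that is orthogonal to all of them. Then $D\cdot p_*\gamma=D^+\cdot\gamma^+$ for every $D\in M(X)$. This number vanishes for $D\in N(X)$, and hence for all $D\in M(X)$. Thus $D^+\in M(X^+)$.

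By the $\partial\bar\partial$-lemma on $W$, forms representing $\kappa$ and $\kappa^+$ differ over $Z\setminus C$ by $dd^c$ of a smooth function. This function descends to $Z\setminus C$, because pluriharmonic functions descend to normal spaces. This proves the assertion on restrictions.

(4) This follows from the formula for $D^+$.
\end{proof}

\begin{thm}[{Fujino \cite{fujino-mmp}, \cite{fujino-cone}}]\label{thm--fujino}
Let $(U,\Delta)$ be an lc pair and $y\in U$. After shrinking $U$ around $y$, the following hold.
\begin{enumerate}
\item If there are lc centers through $y$, then one of them is contained in all the others, and it is normal.
\item There is a projective crepant dlt modification $(U',\Delta')\to(U,\Delta)$ which extracts only divisors of log discrepancy zero, and for which $K_{U'}$ is $\Q$-Cartier. It can be obtained by running an MMP over $U$ from any given projective log resolution.
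\end{enumerate}
\end{thm}

The MMP in (2) does not change the log discrepancies of the lc places of $(U,\Delta)$. Hence, if $\Gamma$ is the crepant pullback of $\Delta$ to the log resolution, it is an isomorphism at the general point of every stratum of $\Gamma^{=1}$.

\begin{thm}[{\cite{hw}, \cite{landi}}]\label{thm--mld}
For every $n$ there is a constant $c_n$ with the following property. If $(S,\Delta)$ is an analytic klt pair with $1\le\dim S\le n$ and $s\in S$, then some divisor over $S$ with center $s$ has log discrepancy at most $c_n$.
\end{thm}

\begin{proof}
We may assume $\dim S\ge2$. We take a small modification as in Theorem \ref{thm--fujino}, discard the boundary, and pass to the index one cover. This reduces the claim to a Gorenstein klt germ.

By \cite[Proposition 4.2]{hw}, applied with the trivial group, there are an algebraic Gorenstein klt germ of the same dimension and log resolutions of the two germs whose central fibers are isomorphic. The isomorphism matches the exceptional divisors and their discrepancies. So the two germs have the same minimal log discrepancy.

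For algebraic Gorenstein klt germs of fixed dimension, minimal log discrepancies are bounded. This is the case of the trivial group in \cite[Theorem 4.1]{hw}, quoted there from a preprint of OpenAI. It also follows from Landi's bound by the dimension \cite[Corollary 1.4]{landi}.
\end{proof}

We next state three analytic theorems in the form in which we use them.

\begin{thm}[{Ohsawa--Takegoshi; \cite{ohsawa}, \cite[Theorem 2.8]{demailly-ext}}]\label{thm--ot}
Let $\Omega$ be a Stein manifold of dimension $m$ with a smooth volume form $\mu$, and let $P\subset\Omega$ be finite. Let $\Psi\le0$ be smooth outside $P$. Assume that near each point of $P$ we have $\Psi=m\log\sum_j|z_j|^2$, where the $z_j$ generate the maximal ideal, and that $\Ric\mu+t\,dd^c\Psi\ge0$ for $0\le t\le2$. Then every function on $P$ extends to a holomorphic function $f$ on $\Omega$ with
$$\int_\Omega|f|^2\mu\le C_m\sum_{x\in P}|f(x)|^2\,\frac{\mu}{(dd^c\sum_j|z_j|^2)^m}(x),$$
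where $C_m$ depends only on $m$.
\end{thm}

\begin{thm}[{Skoda; \cite{skoda}, \cite[Chapter VIII, \S9]{demailly-book}}]\label{thm--skoda}
Let $\Omega$ be a Stein manifold of dimension $m$ with a smooth volume form $\mu$ such that $\Ric\mu\ge0$. Let $\varphi_1,\dots,\varphi_r$ be smooth plurisubharmonic functions, and put $\varphi=\log\sum_je^{\varphi_j}$. If $e^{-(m+2)\varphi}$ is $\mu$-integrable, then there are holomorphic functions $h_j$ with $\sum_jh_j=1$ and
$$\sum_j\int_\Omega|h_j|^2e^{-\varphi_j-(m+1)\varphi}\mu\le(m+1)\int_\Omega e^{-(m+2)\varphi}\mu.$$
\end{thm}

This is Skoda's theorem on surjections of vector bundles, applied to the sum map $\bigoplus_j(\cO,e^{-\varphi_j})\to(\cO,e^{-\varphi})$. The twisting line bundle is $-K_\Omega$ with the metric $e^{-(m+1)\varphi}\mu$.

\begin{thm}[{\cite{bp}, \cite[Theorem 21.1]{hps}}]\label{thm--direct}
Let $h\colon E\to V$ be a projective surjective morphism of connected complex manifolds. Let $L$ be a line bundle on $E$ with a singular metric of semipositive curvature and trivial multiplier ideal. Then the fiberwise $L^2$ metric on $h_*\cO_E(K_{E/V}+L)$ extends to a singular metric of semipositive curvature. That is, $\log|\xi|$ is plurisubharmonic for every local section $\xi$ of the dual sheaf.
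\end{thm}

\begin{lem}\label{lem--density}
Let $g\colon E\to X$ be a morphism from a compact K\"ahler manifold to a space with a K\"ahler form $\omega$, and let $m=\dim g(E)$. Let $\mu_0$ be a measure on $E$ with density in $L^p$ for some $p>1$. Write $g_*\mu_0=\rho_0\,\omega^m$ on $g(E)$. Then $\rho_0\in L^{1+\delta}(\omega^m)$ for some $\delta>0$.
\end{lem}

\begin{proof}
Let $\sigma$ be a K\"ahler form on $E$ and $e=\dim E$. Write $\mu_0=u\sigma^e$ and $g^*\omega^m\wedge\sigma^{e-m}=J\sigma^e$. Locally $J$ dominates the squared modulus of a nonzero holomorphic function, so a small negative power of $J$ is integrable. For general $x$ we have $\rho_0(x)=\int_{g^{-1}(x)}(u/J)\sigma^{e-m}$, and the volume of $g^{-1}(x)$ does not depend on $x$. Jensen's inequality gives
$$\int\rho_0^{1+\delta}\omega^m\le C\int_Eu^{1+\delta}J^{-\delta}\sigma^e.$$
The right side is finite for small $\delta$ by H\"older's inequality.
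\end{proof}

\section{Degrees of local cyclic covers}\label{sec--cover}

Let $V$ be a normal space. We call a singular volume form $\mu$ on $V_{\reg}$ \emph{semipositive} if it is locally $e^{-u}d\lambda$ with $u$ plurisubharmonic, and if it is smooth on a dense Zariski open set.

Such a form is locally bounded from below on $V_{\reg}$. Hence a holomorphic function on a dense Zariski open set that lies in $L^2(\mu)$ extends to $V_{\reg}$, and then to $V$ by normality. A family of such functions that is bounded in $L^2(\mu)$ is a normal family on $V$, because $\cO(V)\to\cO(V_{\reg})$ is an isomorphism of Fr\'echet spaces.

\begin{thm}\label{thm--cover}
Fix a compact space $X$ with a K\"ahler form $\omega$, an integer $m\ge1$, and $\delta>0$. Then there is an integer $r_0$ with the following property. Suppose that we are given
\begin{itemize}
\item a normal Stein space $V$ of dimension $m$, and a cyclic group $G$ of order $r$ acting on $V$ with a fixed point $o$;
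\item a $G$-invariant semipositive volume form $\mu$ on $V$;
\item a dense $G$-invariant Zariski open set $\Omega\subset V_{\reg}$ on which $G$ acts freely, and a holomorphic immersion $\pi\colon\Omega\to X$ whose nonempty fibers are the $G$-orbits;
\item a smooth $G$-invariant function $\psi\le0$ on $\Omega$ with $dd^c\psi=\pi^*\omega$.
\end{itemize}
Write $\mu=e^{\psi}\rho\,\pi^*\omega^m$ on $\Omega$. If $\int_\Omega\rho^{1+\eta}\pi^*\omega^m<\infty$ for all $0\le\eta\le\delta$, then $r\le r_0$.
\end{thm}

\begin{proof}
After removing the zero set of an invariant holomorphic function, we may assume that $\Omega$ is Stein and that $\mu$ is smooth on $\Omega$. Below, the numbers $N_0$, $N$, $\eta$, $a$, $k$ depend only on $X$, $\omega$, $m$, $\delta$. The constants $c$ and $C$ may depend on all the given data.

\medskip\noindent\textbf{Step 1.} We bound the Bergman kernel of each character from below.

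Cover $X$ by finitely many charts, each embedded in a ball of diameter less than one. For $x\in X$, choose a chart with coordinates $z$ that contains $x$ well in its interior, and multiply $\log|z-z(x)|^2$ by a fixed cut-off function of that chart. This gives a function $g_x\le0$ on $X$ that is smooth outside $x$ and equals $\log|z-z(x)|^2$ near $x$. Moreover, $dd^cg_x\ge-N_0\omega$ for a constant $N_0\ge1$ independent of $x$. Put $N=2mN_0$.

For a character $\chi$ of $G$, let $\mathcal H_\chi\subset L^2(\mu)$ be the Hilbert space of holomorphic functions $f$ on $V$ with $f\circ g=\chi(g)f$ for all $g\in G$. Put
$$\mathcal B_\chi(x)=\sup\{|f(x)|^2 : f\in\mathcal H_\chi,\ \|f\|\le1\}.$$
Fix $x\in\Omega$. We apply Theorem \ref{thm--ot} to the volume form $e^{-N\psi}\mu$, the weight $\Psi=m\,\pi^*g_{\pi(x)}$, and the function $gx\mapsto\chi(g)$ on the orbit of $x$. Projecting the extension to the $\chi$-eigenspace, we obtain $f\in\mathcal H_\chi$ with $f(x)=1$ and
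$$\int|f|^2\mu\le\int|f|^2e^{-N\psi}\mu\le Ce^{-(N-1)\psi(x)}\rho(x).$$
Thus $\mathcal B_\chi\ge c\,e^{(N-1)\psi}\rho^{-1}$ on $\Omega$. Put $\eta=\min\{\delta,1/N\}$, so that $\eta<1$. Since $\psi\le0$, we get
\begin{equation}\label{eq--bergman}
\int\mathcal B_\chi^{-\eta}\mu\le C\int_\Omega e^{(1-(N-1)\eta)\psi}\rho^{1+\eta}\pi^*\omega^m<\infty.
\end{equation}

\medskip\noindent\textbf{Step 2.} We choose one function for each character.

Let $(e_j)$ be an orthonormal basis of $\mathcal H_\chi$, and let $(\gamma_j)$ be independent standard complex Gaussian variables. The function $\sum_j|e_j|^2=\mathcal B_\chi$ is locally bounded. So the series $\sum_j\gamma_je_j$ converges almost surely in $L^2_{\rm loc}(V_{\reg})$, and its sum is a holomorphic $\chi$-eigenfunction on $V$. The expectation of $|\sum_j\gamma_je_j(x)|^{-2\eta}$ is $\Gamma(1-\eta)\mathcal B_\chi(x)^{-\eta}$. By \eqref{eq--bergman} and Fubini's theorem, there is a holomorphic $\chi$-eigenfunction $f_\chi$ with
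\begin{equation}\label{eq--eigen}
\int|f_\chi|^{-2\eta}\mu<\infty.
\end{equation}
We replace $V$ by a relatively compact invariant Stein neighborhood of $o$. Then the $r$ functions $f_\chi$ are bounded.

\medskip\noindent\textbf{Step 3.} We bound the number of characters.

Put $a=\eta/(m+2)$ and $k=\lceil m/a\rceil$. We show that $r\le r_0:=k^m$. Suppose that $r>k^m$, and let $x\in\Omega$. The jets of order less than $k$ at $x$ form a space of dimension at most $k^m$. Hence there is a linear combination $f=\sum_\chi c_\chi f_\chi$ with $\max_\chi|c_\chi|=1$ that vanishes to order at least $k$ at $x$.

For $g\in G$ put $\varphi_g=a\log|f\circ g|^2$, and let $\varphi=\log\sum_ge^{\varphi_g}$. These functions are bounded from above independently of $x$. Choose $\chi$ with $|c_\chi|=1$. Since $c_\chi f_\chi$ is the average of the functions $\chi(g)^{-1}f\circ g$, we have $e^{\varphi}\ge|f_\chi|^{2a}$. By \eqref{eq--eigen}, the integral $\int e^{-(m+2)\varphi}\mu$ is bounded independently of $x$.

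We apply Theorem \ref{thm--skoda} on the complement in $\Omega$ of the zeros of the functions $f\circ g$. We obtain holomorphic functions $h_g$ with
$$\sum_{g\in G}h_g=1,\qquad\int|h_g|^2\,|f\circ g|^{-2a}\mu\le C,$$
where $C$ does not depend on $x$. In particular, the $h_g$ extend to $V$ and stay in a normal family as $x$ varies. Since $ak\ge m$, the function $|f\circ g|^{-2a}$ is not integrable near $g^{-1}x$. Therefore $h_g(g^{-1}x)=0$.

Now let $x$ tend to $o$. Then every $g^{-1}x$ tends to $o$, so $h_g(o)$ tends to zero for every $g$. This contradicts $\sum_gh_g(o)=1$.
\end{proof}

\section{Linear forms attached to divisors}\label{sec--forms}

\begin{setup}\label{setup}
Let $X$ be a normal compact K\"ahler space of dimension $n$ with a K\"ahler form $\omega$. We consider a generalized pair on $X$ with boundary $B$, nef part $\theta+\omega$, and adjoint class $\kappa$, in one of the following two cases.
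\begin{itemize}
\item[(klt)] The pair is generalized klt, and $\theta$ is a smooth closed semipositive $(1,1)$-form on a resolution of $X$.
\item[(lc)] $(X,B)$ is an lc pair, $\theta=0$, and $K_Y+B_Y$ is $\R$-Cartier on every model $Y$ under consideration.
\end{itemize}
We omit pullbacks from the notation when no confusion can arise.

\smallskip\noindent\emph{Admissible models.}
For a model $Y$ of a $\kappa$-MMP, let $Y^\circ\subset Y$ be the Zariski open set on which all the steps from $X$ to $Y$ are isomorphisms. We also regard it as an open subset of each earlier model. Its complement in $Y$ has codimension at least two. By Lemma \ref{lem--step}(1), log discrepancies do not decrease from $X$ to $Y$, and they increase strictly for divisors centered in $Y\setminus Y^\circ$. So every lc center of $Y$ meets $Y^\circ$.

Fix a model $X_0$. Let $V_0$ be either $X_0$ or an lc center of $X_0$, of dimension $m\ge1$. Let $\Sigma$ be the union of the lc centers of $X_0$ of dimension less than $m$. We call a model $Y$ \emph{admissible} if it is obtained from $X_0$ by steps that are isomorphisms near $\Sigma$ and at the general point of every lc center. We regard $\Sigma$ as a subset of each admissible model.

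\smallskip\noindent\emph{Fixed data.}
Choose a blow-up of $X$ with center outside $X_0^\circ$ that dominates $X_0$. On it choose an effective $\Q$-Cartier divisor $H$, lying over $X\setminus X_0^\circ$, such that $\omega-H$ is a K\"ahler class. Let $W$ be a log resolution that is projective over $X$, dominates this blow-up, and carries $\theta$. Let $\Theta$ be the divisor on $W$ that computes the log discrepancies of the generalized pair on $X_0$.

If $V_0=X_0$, put $E=W$. Otherwise let $E$ be minimal among the strata of $\Theta^{=1}$ that map onto $V_0$. Define $\Theta_E$ by adjunction. By minimality, $\Theta_E^{=1}$ maps into $\Sigma$. A \emph{test divisor} is a prime divisor $w$ over $E$ whose center on $X_0$ is not contained in $\Sigma$.

In case (klt) we have $\Sigma=\emptyset$ and $E=W$. Every model after $X_0$ is then admissible, and every divisor over $X$ is a test divisor.

\smallskip\noindent\emph{Data attached to an admissible model $Y$.}
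Take a projective log resolution $q\colon\hat W\to Y$ that dominates $W$ and the intermediate models and is isomorphic to $W$ over $Y^\circ$. Let $\hat E$ be the strict transform of $E$, and let $\hat\Theta$ be the crepant pullback of $\Theta$. By Lemma \ref{lem--step}(3), every $D\in M(X_0)$ has a transform $D_Y$, and
$$q^*D_Y=D+F_Y(D),\qquad q^*\omega_Y=\omega+P_Y.$$
Here $F_Y(D)$ and $P_Y$ are $q$-exceptional $\R$-divisors lying over $Y\setminus Y^\circ$, and $P_Y\ge0$ by the negativity lemma. Write $\kappa_0$ and $\omega_0$ for the transforms of $\kappa$ and $\omega$ on $X_0$, and put $\Gamma=\hat\Theta+F_Y(\kappa_0)-P_Y$. Then
\begin{equation}\label{eq--gamma}
K_{\hat W}+\Gamma+\theta=q^*(\kappa_Y-\omega_Y),\qquad q_*\Gamma=B_Y\ge0,\qquad\Gamma\le\hat\Theta-P_Y.
\end{equation}
In case (lc), $\Gamma$ is the crepant pullback of $B_Y$. So $(Y,B_Y)$ is lc and has the same lc centers as the generalized pair on $Y$. In both cases adjunction gives a sub-pair $(\hat E,\Gamma_{\hat E})$, which is sub-klt over $Y\setminus\Sigma$.

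For a test divisor $w$ we define $\ell_{Y,w}\in M(X_0)^*$ and two real numbers by
\begin{gather*}
\ell_{Y,w}(D)=\ord_w\bigl(F_Y(D)|_{\hat E}\bigr),\\
a_Y(w)=a_0(w)-\ell_{Y,w}(\kappa_0),\qquad b_Y(w)=\ord_w\bigl(P_Y|_{\hat E}\bigr),
\end{gather*}
where $a_0(w)$ is the log discrepancy of $w$ with respect to $(E,\Theta_E)$. Then $a_Y(w)\ge a_0(w)>0$ and $b_Y(w)\ge0$. The sum $a_Y(w)+b_Y(w)$ is the log discrepancy of $w$ with respect to $(\hat E,\Gamma_{\hat E})$.
\end{setup}

In the rest of this section, constants do not depend on the admissible model or on the test divisor. We fix a norm on $M(X_0)$.

The sub-pair $(E,\Theta_E)$ is log smooth, and no test divisor is centered in $\Theta_E^{=1}$. Hence for each fixed effective $\R$-divisor $T$ on $E$ there is a constant $C_T$ such that
\begin{equation}\label{eq--fixed}
\ord_wT\le C_T\,a_0(w)\qquad\text{for every test divisor }w.
\end{equation}

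\begin{lem}\label{lem--norm}
There is a constant $C$ such that $\|\ell_{Y,w}\|\le C\bigl(a_Y(w)+b_Y(w)\bigr)$.
\end{lem}

\begin{proof}
On the blow-up that carries the K\"ahler class $\omega-H$, every real cohomology class of degree two is represented by a smooth form. Such a form is obtained from a \v Cech cocycle and a partition of unity. It follows that there is $C_1>0$ such that $C_1(\omega-H)\pm D$ is non-negative on all curves, for every $D\in M(X_0)$ of norm at most one.

On $\hat W$, this class is numerically equivalent over $Y$ to $-\bigl(C_1(P_Y+H)\pm F_Y(D)\bigr)$. Since $q_*H\ge0$, the negativity lemma gives $C_1(P_Y+H)\pm F_Y(D)\ge0$. We restrict to $\hat E$ and apply \eqref{eq--fixed} to $H|_E$.
\end{proof}

\begin{lem}\label{lem--witness}
For every point $y\in q(\hat E)\setminus\Sigma$ there is a test divisor $w$ whose center on $Y$ is $y$ and which satisfies $a_Y(w)+b_Y(w)\le c_n$.
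\end{lem}

\begin{proof}
Let $U$ be a small Stein neighborhood of $y$. We first find a klt pair $(S,\Delta_S)$, projective over $U$, that is bimeromorphic to a component of $\hat E\cap q^{-1}(U)$ meeting $q^{-1}(y)$. Its log discrepancies will be at least those of $(\hat E,\Gamma_{\hat E})$.

In case (lc), apply Theorem \ref{thm--fujino}(2) to $(U,B_Y)$, starting from $\hat W$. Let $S$ be the strict transform of the chosen component, and define $\Delta_S$ by dlt adjunction. The two sets of log discrepancies are then equal.

In case (klt), $-(K_{\hat W}+\Gamma)$ is nef and big over $U$. So it is $\R$-linearly equivalent to some $\Xi\ge0$ for which $(\hat W,\Gamma+\Xi)$ is sub-klt over $U$. Then $(U,q_*(\Gamma+\Xi))$ is klt, and Theorem \ref{thm--fujino}(2) gives a small modification $S\to U$ with $(S,0)$ klt. The inequality of log discrepancies follows from \eqref{eq--gamma} and the negativity lemma over $S$, since $\theta$ is nef and $B_Y\ge0$.

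By Theorem \ref{thm--mld}, there is a divisor over a point of $S$ above $y$ whose log discrepancy with respect to $(\hat E,\Gamma_{\hat E})$ is at most $c_n$. Its center on $\hat E$ is a compact subvariety of $q^{-1}(y)$. Let $w$ be the divisor obtained by blowing up this center. Since $(\hat E,\Gamma_{\hat E})$ is log smooth and sub-lc, $w$ has the smallest log discrepancy among the divisors with that center.
\end{proof}

\begin{thm}\label{thm--index}
There is a positive integer $I$ such that $I\,\ell_{Y,w}(D)\in\Z$ for every admissible model $Y$, every test divisor $w$, and every $D\in M(X_0)$ that comes from $H^2(X_0,\Z)$.
\end{thm}

\begin{proof}
Let $d\in H^2(X_0,\Z)$ represent $D$. Choose a point $y\notin\Sigma$ in the center of $w$ on $Y$. Let $U$ be the intersection of $Y$ with a small ball around $y$ in a local embedding, and put $U^\circ=U\cap Y^\circ$. By the local conic structure, $U$ is contractible, $U^\circ$ has finitely generated homology, and the homotopy type of $U^\circ$ does not change when the ball shrinks. We shrink the ball freely below. We assume that its closure is disjoint from $\Sigma$.

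\medskip\noindent\textbf{Step 1.} We construct a cyclic cover.

By Lemma \ref{lem--step}(3), $D|_{U^\circ}=D_Y|_{U^\circ}=0$ in real cohomology. So $d|_{U^\circ}$ has finite order $r$. The pullback of $rd$ to $q^{-1}(U)$ vanishes on $q^{-1}(U^\circ)$. Hence it is the class of an integral $q$-exceptional divisor. By the negativity lemma this divisor equals $-rF_Y(D)$ over $U$. Thus $r\,\ell_{Y,w}(D)\in\Z$, and it suffices to bound $r$.

By the universal coefficient theorem, $H_1(U^\circ,\Z)$ has a cyclic quotient $G$ of order $r$. By the Grauert--Remmert theorem, the corresponding \'etale cover extends to a finite $G$-cover $\tilde U\to U$ with $\tilde U$ normal. It is \'etale in codimension one. It stays connected when $U$ shrinks, so there is a single point $o$ over $y$.

Let $V\subset\tilde U$ be the preimage of $q(\hat E)$. If $m=n$, then $V=\tilde U$. If $m<n$, we are in case (lc), and the components of $V$ are lc centers of the pullback of $(U,B_Y)$. This pair has no lc center of dimension less than $m$. By Theorem \ref{thm--fujino}(1), $V$ is irreducible and normal. In both cases $V$ is a normal Stein space on which $G$ acts with the fixed point $o$.

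Since $Y^\circ$ is an open subset of $X$, there is a dense invariant Zariski open set $\Omega\subset V_{\reg}$ with an immersion $\pi\colon\Omega\to X$ whose nonempty fibers are free $G$-orbits. The image of $\pi$ lies in the image of $E$.

\medskip\noindent\textbf{Step 2.} We construct a potential and a measure over $U$.

The classes $\omega_Y$ and $\kappa_Y$ are represented by forms that have smooth potentials on $U$. By the $\partial\bar\partial$-lemma on $\hat W$ and \eqref{eq--gamma}, there are a function $\psi\le0$ and a singular volume form $\hat\mu$ on $q^{-1}(U)$ with
$$dd^c\psi=\omega+[P_Y],\qquad\Ric\hat\mu=\theta+[\Gamma].$$
Over $U^\circ$ the function $\psi$ is constant on the fibers of $q$. After shrinking $\Omega$, it induces a smooth invariant function on $\Omega$ with $dd^c\psi=\pi^*\omega$.

Let $\mu_{\hat E}$ be the residue of $\hat\mu$ along $\hat E$. In local coordinates it is obtained by deleting the factors $\sqrt{-1}\,dz_j\wedge d\bar z_j/|z_j|^2$ for the components of $\Gamma^{=1}$ that cut out $\hat E$, and restricting what remains. If $m=n$, then $\mu_{\hat E}=\hat\mu$.

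Fix a measure $\mu_0$ on $E$ that is locally a smooth volume form multiplied by $\prod_j|z_j|^{-2t_j}$, where $\Theta_E^{<1}=\sum_jt_j\{z_j=0\}$. Its density is in $L^p$ for some $p>1$. Let $\rho_0$ and $\delta$ be given by Lemma \ref{lem--density} for $E\to X$. They do not depend on $Y$, $y$ or $D$.

The steps from $X_0$ to $Y$ are isomorphisms near $\Sigma$. So the image of $\hat E\cap q^{-1}(U)$ in $E$ is relatively compact in $E\setminus\Theta_E^{=1}$. The inequality $\Gamma\le\hat\Theta-P_Y$ now gives
\begin{equation}\label{eq--measure}
\mu_{\hat E}\le C'e^{\psi}\mu_0\qquad\text{over }U.
\end{equation}
The constant $C'$ may depend on $Y$ and $y$.

\medskip\noindent\textbf{Step 3.} We construct a $G$-invariant semipositive volume form $\mu$ on $V$ such that
\begin{equation}\label{eq--mu}
\mu\le C'e^{\psi}\,\pi^*(\rho_0\,\omega^m).
\end{equation}

Suppose that $m=n$. Let $\mu$ be the pullback of $\hat\mu$ to $V$. Since $B_Y\ge0$, $\theta\ge0$, and $V\to U$ is \'etale in codimension one, the local weights of $\mu$ are plurisubharmonic outside an analytic set of codimension at least two. They extend across that set, so $\mu$ is semipositive. In this case \eqref{eq--mu} is \eqref{eq--measure}.

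Suppose that $m<n$, so that $\theta=0$. Take a projective log resolution $\tilde W\to\tilde U$ that maps to $\hat W$ and equals the fiber product over $U^\circ$. Let $\tilde E$ be a component of the strict preimage of $\hat E$ that meets the fiber over $o$. It is a stratum of the crepant pullback of $B_Y$, and $h\colon\tilde E\to V$ is projective and surjective. Adjunction gives a sub-klt pair $(\tilde E,\tilde\Gamma)$. The pullback $\tilde\mu$ of $\mu_{\hat E}$ satisfies $\Ric\tilde\mu=[\tilde\Gamma]$.

By Theorem \ref{thm--fujino}(2) and dlt adjunction, $(\tilde E,\tilde\Gamma)$ is crepant bimeromorphic over $V$ to a klt pair $(S,\Delta_S)$ with $\Delta_S\ge0$. Locally over $V$, a section of $\cO(\lceil-\tilde\Gamma\rceil)$ is a meromorphic function that is locally square integrable for $\tilde\mu$. Since $\Delta_S\ge0$, such a function is holomorphic on $S$. It is therefore locally bounded, and so holomorphic on $\tilde E$. Hence
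$$h_*\cO_{\tilde E}(\lceil-\tilde\Gamma\rceil)=h_*\cO_{\tilde E}.$$

Put $L=-K_{\tilde E}+\lceil-\tilde\Gamma\rceil$. The form $\tilde\mu$ defines a metric on $L$ whose curvature is the fractional part of $\tilde\Gamma$. This metric is semipositive and has trivial multiplier ideal. Over $V_{\reg}$ we have
$$h_*\cO_{\tilde E}(K_{\tilde E/V}+L)=h_*\cO_{\tilde E}\otimes\cO_V(-K_V).$$
In a chart of $V_{\reg}$, the trace $h_*\cO_{\tilde E}\to\cO_V$ is a section of the dual of this sheaf. Near a general point write $h_*\tilde\mu=\sum_j\mu_j$, with one term for each component of the fiber. The squared norm of the trace is then $\sum_j(d\lambda/\mu_j)$. By Theorem \ref{thm--direct}, the volume form
$$\mu'=\Bigl(\sum_j\mu_j^{-1}\Bigr)^{-1}$$
has plurisubharmonic weights on $V_{\reg}$. It is smooth on the open set over which $(\tilde E,\tilde\Gamma)$ is relatively log smooth. Put
$$\mu=\Bigl(\sum_{g\in G}(g^*\mu')^{-1}\Bigr)^{-1}.$$
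This form is $G$-invariant and semipositive, and $\mu\le\mu'\le h_*\tilde\mu$. For general $x\in\Omega$, the fiber $h^{-1}(x)$ is a union of components of the fiber of $E$ over $\pi(x)$. Integrating \eqref{eq--measure} along the fibers gives \eqref{eq--mu}.

\medskip\noindent\textbf{Step 4.} We bound $r$.

The map $\pi$ is $r$-to-one onto its image, and $\rho_0\in L^{1+\delta}(\omega^m)$. By \eqref{eq--mu}, the hypotheses of Theorem \ref{thm--cover} hold with the fixed data $X$, $\omega$, $m$, $\delta$. Hence $r\le r_0$, and we may take $I=r_0!$.
\end{proof}

\begin{cor}\label{cor--finite}
For every $c>0$, the forms $\ell_{Y,w}$ with $a_Y(w)+b_Y(w)\le c$ make up a finite set $\mathcal L(c)\subset M(X_0)^*$.
\end{cor}

\begin{proof}
They lie in a lattice by Theorem \ref{thm--index}, and in a bounded set by Lemma \ref{lem--norm}.
\end{proof}

\section{Separation of K\"ahler cones}\label{sec--sep}

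We keep Setup \ref{setup}. Consider a step $Y\dashrightarrow Y^+$ between admissible models, with $\Phi$ and $\zeta$ as in Lemma \ref{lem--step}. We regard $\zeta$ as a linear form on $M(X_0)$ through $D\mapsto D_Y$. For a test divisor $w$ put $\phi(w)=\ord_w(\Phi|_{\hat E})\ge0$. Then
\begin{equation}\label{eq--change}
\begin{gathered}
\ell_{Y^+,w}-\ell_{Y,w}=\phi(w)\,\zeta,\\
a_{Y^+}(w)-a_Y(w)=\phi(w),\qquad b_{Y^+}(w)-b_Y(w)=\phi(w)\,\zeta(\omega_0).
\end{gathered}
\end{equation}

We call the step \emph{active} if $\Phi|_{\hat E}\ne0$. Equivalently, the image of the transform of $V_0$ meets the set $C$ of Lemma \ref{lem--step}. In case (klt) every step is active. By Lemma \ref{lem--step}(1) and Lemma \ref{lem--witness}, an active step has a \emph{witness}, by which we mean a test divisor $w$ with
$$\phi(w)>0,\qquad a_{Y^+}(w)+b_{Y^+}(w)\le c_n.$$

The next lemma corresponds to the perturbation statement \cite[Proposition 3.1]{has}. Its proof does not use lengths of extremal rays.

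\begin{lem}\label{lem--slope}
There is a constant $C$ such that $b_Y(w)\le C\,a_Y(w)$ for every admissible model $Y$ and every test divisor $w$.
\end{lem}

\begin{proof}
Consider an active step with $\zeta(\omega_0)>0$, and let $w$ be a witness. By \eqref{eq--change}, both $\ell_{Y,w}$ and $\ell_{Y^+,w}$ belong to $\mathcal L(c_n)$. Their difference determines $\zeta$, since $\phi(w)>0$ and $\zeta(\kappa_0)=-1$. So only finitely many such $\zeta$ occur. Hence there is $C_1>0$ with $\zeta(\omega_0)\le C_1$ for all active steps.

Now let $w$ be any test divisor. Summing \eqref{eq--change} over the steps from $X_0$ to $Y$ gives $b_Y(w)\le b_{X_0}(w)+C_1a_Y(w)$. By \eqref{eq--fixed}, $b_{X_0}(w)$ is at most a fixed multiple of $a_0(w)$, and $a_0(w)\le a_Y(w)$.
\end{proof}

\begin{prop}\label{prop--sep}
Let $X_0\dashrightarrow X_1\dashrightarrow\cdots$ be a sequence of steps between admissible models. Assume that no step contracts a divisor. Assume also that for each $i$ there is $D_i\in N(X_0)$ whose transform on $X_i$ is numerically equivalent to a K\"ahler class. Then only finitely many of the steps are active.
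\end{prop}

\begin{proof}
Let $J$ be the set of indices $j$ such that $X_{j-1}\dashrightarrow X_j$ is active. Choose a witness $w_j$ for each $j\in J$. For $i\le j$ we have $a_{X_i}(w_j)\le a_{X_j}(w_j)\le c_n$. By Lemma \ref{lem--slope}, all the forms $\ell_{X_i,w_j}$ with $i\le j$ therefore lie in the finite set $\mathcal L=\mathcal L((1+C)c_n)$.

Let $i<j$ be elements of $J$, and put
$$\xi=\ell_{X_j,w_j}-\ell_{X_i,w_j}\in\mathcal L-\mathcal L.$$
For $D\in N(X_0)$, the divisor $F_{X_j}(D)-F_{X_i}(D)$ is exceptional over both $X_i$ and $X_j$. Its class is the pullback of $D_{X_j}$ minus the pullback of $D_{X_i}$. By the negativity lemma, it is effective if $D_{X_i}$ is non-negative on curves, and its negative is effective if $D_{X_j}$ is non-negative on curves. Hence
$$\xi(D_j)\le0\qquad\text{and}\qquad\xi(D_i+\epsilon\kappa_0)\ge0\quad\text{for small }\epsilon>0.$$
Since $w_j$ is a witness, $\xi(\kappa_0)=a_{X_i}(w_j)-a_{X_j}(w_j)<0$. It follows that $\xi(D_i)>0$.

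Thus the subsets $\{\xi\in\mathcal L-\mathcal L:\xi(D_j)>0\}$ of the finite set $\mathcal L-\mathcal L$ are pairwise distinct for $j\in J$. So $J$ is finite.
\end{proof}

\section{Main results and applications}\label{sec--main}

\begin{thm}\label{thm--term}
In both cases of Setup \ref{setup}, every $\kappa$-MMP terminates. In case {\rm(klt)}, there are only finitely many sequences of steps starting from $X$.
\end{thm}

\begin{proof}
Suppose that there is an infinite $\kappa$-MMP, with models $Y_j$. We discard finitely many steps in order to apply Proposition \ref{prop--sep}.

Fix a resolution $X'$ of $X$. The prime divisors of $X'$ that are contracted on $Y_j$ have linearly independent classes in $H^2(X',\R)$, by the negativity lemma. Hence only finitely many steps contract a divisor.

Let $T_j\subset H^2(X',\R)$ be spanned by these classes and by $p_*q^*N(Y_j)$, where $p$ and $q$ are the morphisms from a common resolution to $X'$ and $Y_j$. By Lemma \ref{lem--step}(3) the spaces $T_j$ increase. So they are constant for $j\ge j_0$, for some $j_0$. Let $j\ge i\ge j_0$, and let $\alpha$ be a K\"ahler class on $Y_j$. The kernel of $p_*$ is spanned by the $p$-exceptional divisors, and these are $q$-exceptional. Since $T_i=T_j$, there is $D\in N(Y_i)$ such that $q^*(\alpha-D_{Y_j})$ is the class of a $q$-exceptional $\R$-divisor. This divisor is zero by the negativity lemma. Thus $D_{Y_j}$ is numerically equivalent to $\alpha$.

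Every lc center of $Y_{j+1}$ is the transform of an lc center of $Y_j$, and there are finitely many lc centers. So all late steps are isomorphisms at the general point of every lc center. Among the remaining lc centers and the whole space, choose one of minimal dimension $m$ whose transforms meet the preimage of $C$ for infinitely many steps. Then $m\ge1$, and all sufficiently late steps are isomorphisms near the lc centers of dimension less than $m$.

Let $X_0$ be a sufficiently late model, and let $V_0\subset X_0$ be the chosen subvariety. The remaining sequence satisfies the assumptions of Proposition \ref{prop--sep} and has infinitely many active steps. This contradiction proves termination.

In case (klt), let $X_0$ be any model, and consider a step $X_0\dashrightarrow Y$ with a witness $w$. Then $\ell_{Y,w}=\phi(w)\zeta$ belongs to the finite set $\mathcal L(c_n)$, and it determines $\zeta$. By Lemma \ref{lem--step}(2), only finitely many steps start from $X_0$. As in \cite[Theorem 7.2]{has}, K\"onig's lemma now shows that the tree of all sequences of steps is finite.
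\end{proof}

The following theorem contains Theorems \ref{thm--main} and \ref{thm--models}. The parameter $s$ appears in the projective setting in \cite[Theorem 1.4]{hh}.

\begin{thm}\label{thm--general}
Let $(X,B+\beta)$ be a generalized klt pair on a compact K\"ahler space, and put $\kappa=K_X+B+\beta_X$. Suppose that $B+\beta_X+s\kappa+\tau$ is big for some $s\in\R$ and $\tau\in N(X)$. Then there are only finitely many sequences of steps of a $\kappa$-MMP in which the transform of $\tau$ is zero on every contracted ray. In particular, their lengths are bounded.
\end{thm}

\begin{proof}
By Demailly's regularization theorem (see \cite{boucksom}), on a sufficiently high resolution $\nu\colon X'\to X$ we can write
$$B'+\beta+\nu^*(s\kappa+\tau)=\alpha+Q.$$
Here $\alpha$ is a K\"ahler class and $Q$ is an $\R$-divisor with $\nu_*Q\ge0$. We may assume that the union of the supports of $B'$ and $Q$ has simple normal crossings. For $0<t\ll1$ we have $1+ts>0$ and
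$$\nu^*\bigl((1+ts)\kappa+t\tau\bigr)=K_{X'}+\bigl((1-t)B'+tQ\bigr)+\bigl((1-t)\beta+t\alpha\bigr).$$
The divisor $(1-t)B'+tQ$ has coefficients less than one, and its pushforward is effective. The class $(1-t)\beta+t\alpha$ is K\"ahler. So it is the class of $\theta+\nu^*\omega$ for a small K\"ahler form $\omega$ on $X$ and a K\"ahler form $\theta$ on $X'$.

Thus $(1+ts)\kappa+t\tau$ is an adjoint class as in case (klt) of Setup \ref{setup}. By Lemma \ref{lem--step}(4), each sequence in the statement is an MMP for this class. We conclude by Theorem \ref{thm--term}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm--main} and \ref{thm--models}]
Apply Theorem \ref{thm--general} with $\tau=0$. Take $s=0$ if $B+\beta_X$ is big, and $s\gg0$ if $K_X+B+\beta_X$ is big.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm--lc}]
This is case (lc) of Theorem \ref{thm--term}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor--cy}]
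On a suitable resolution write $\nu^*\alpha=\alpha'+Q$, where $\alpha'$ is K\"ahler and $Q\ge0$. For small $t>0$, the boundary $B+t\nu_*Q$ and the nef part $t\alpha'$ define a generalized klt pair. Its adjoint class is the big class $t\alpha$. Theorem \ref{thm--main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor--trans}]
Let $\tau$ be a large multiple of the given class, so that $B+\beta_X+\tau$ is big. By Lemma \ref{lem--step}(3) and induction, $\tau$ and its transform on any model have the same pullback to a common resolution. Hence the transform is zero on all curves. Theorem \ref{thm--general} therefore applies to every sequence of steps.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor--scaling}]
Let $\omega$ be the scaling class, and suppose that all scaling numbers $\lambda_i$ are greater than some $\lambda>0$. On the $i$-th ray, the transform of $K_X+B$ is negative and the transform of $K_X+B+\lambda_i\omega$ is zero. So the transform of $K_X+B+\lambda\omega$ is negative on it. By Lemma \ref{lem--step}(4), the sequence is a $(K_X+B+\lambda\omega)$-MMP. It is finite by Theorem \ref{thm--lc}.
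\end{proof}

\end{document}
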